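\documentclass[10pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\X{{\mathfrak X}}
\newcommand\BS{{\mathfrak B}}
\newcommand\CS{{\mathfrak C}}
\newcommand\DS{{\mathfrak D}}
\newcommand\fraka{{\mathfrak a}}
\newcommand\al{\alpha}
\newcommand\la{\lambda}
\newcommand\om{\omega}
\newcommand\ph{\varphi}
\newcommand\ti{\vartheta}
\newcommand\wt{\widetilde}
\newcommand\fall[1]{^{\downarrow #1}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\HH}{\mathrm{H}}

\begin{document}

\title{An Edrei--Thoma theorem for isotropic flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G/P$ be a symplectic or orthogonal partial flag variety whose rank
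tends to infinity. We prove that the degree of a Richardson variety
$\X_w\cap\X^v$, divided by the degree of $\X_w$, is asymptotically a value
of the Schubert polynomial of $v$ at a point read off from $w$. This
determines the Martin boundary of the Bruhat order with Chevalley
multiplicities, and all the real specializations at which the Schubert,
theta, or eta polynomials are nonnegative. We also show that arbitrary
irreducible subvarieties of $G/P$ produce no further limits.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The Edrei--Thoma theorem \cite{ASW, E, Th} lists the homomorphisms from
the ring of symmetric functions to $\R$ which are nonnegative on all Schur
functions. Equivalently, it describes the real points of the stable
cohomology ring of the Grassmannian at which every Schubert class is
nonnegative. Vershik and Kerov \cite{VK} explained the answer by an
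asymptotic formula. If $f^{\nu/\mu}$ is the number of standard tableaux of
shape $\nu/\mu$, then for large $\nu$ the ratio $f^{\nu/\mu}/f^\nu$ is
close to a value of the Schur function $s_\mu$, taken at the normalized row
and column lengths of $\nu$. The limits of these ratios form the {\em
Martin boundary} of Young's lattice. Note that $f^\nu$ and $f^{\nu/\mu}$
are the degrees of a Schubert variety and of a Richardson variety.

Nazarov \cite{N} and Ivanov \cite{I} obtained the corresponding theorems
for the Schur $Q$-functions, that is, for the Grassmannians of maximal
isotropic subspaces. Later work treated deformations of these two bases:
the Jack polynomials \cite{KOO}, the Macdonald polynomials, for which
Matveev proved Kerov's conjecture \cite{Mat}, and the $K$-theoretic Schur
and Schur $Q$-functions \cite{Y, Mar}.

The same questions make sense for every isotropic flag variety, because its
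Schubert classes stabilize to the polynomials of Billey and Haiman
\cite{BH}. To our knowledge they have remained open in all the other cases,
beginning with the non-maximal isotropic Grassmannians and their theta and
eta polynomials \cite{BKT1, BKT2}. The known asymptotic results depend on
exact formulas for the ratios of degrees. For a general parabolic subgroup
there is not even a hook length formula for the denominator, and one
covering relation in the Bruhat order may exchange two entries of very
different sizes. The purpose of this paper is to solve these problems for
all parabolic subgroups in types B, C, and D.

Here is the asymptotic formula in type C; the notation is explained in \S
\ref{prelims}. Fix integers $0\leq a_1<\cdots<a_p=k$, and let $\X$ be the
variety of isotropic flags in $\C^{2n}$ with dimensions $n-a_i$, for $n$
large. Its Schubert varieties $\X_w$, of dimension $\ell(w)$, and the
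opposite Schubert varieties $\X^w$ are indexed by the signed permutations
$w$ with descents among the $a_i$. Degrees are taken with respect to an
ample class $L=\sum_i l_{a_i}[\X^{s_{a_i}}]$. Set $l=\sum_i l_{a_i}$ and
$\la_j=\sum_{a_i\geq j}l_{a_i}$. Let $\|w\|$ be the sum of $|w_j|$ over
those $j$ with $j\leq k$ or $w_j<0$, and for such $j$ put
\[
y_j(w)=\frac{w_j}{\la_j\|w\|}\ \ \text{if } w_j>0, \qquad
y_j(w)=\frac{w_j}{(2l-\la_j)\|w\|}\ \ \text{if } w_j<0.
\]
Let $x(w)$ be the list of the numbers $|y_j(w)|$ with $w_j<0$. We prove
that for fixed $v$, and uniformly over all $w$ of length $N$,
\begin{equation}
\label{intro}
\frac{\deg(\X_w\cap\X^v)}{\deg(\X_w)}=
\CS_v\bigl(x(w)\,;y_1(w),\ldots,y_k(w)\bigr)+O(N^{-1/4}\log N),
\end{equation}
where $\CS_v(X\,;Y)$ is the Billey--Haiman Schubert polynomial.

Formula (\ref{intro}) identifies the Martin boundary, and shows that all of
its points are minimal. It also gives the analogue of the Edrei--Thoma
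theorem. A specialization is nonnegative on all the $\CS_v$ if and only if
it restricts to one of Nazarov's specializations in the $X$ variables, and
{\em each negative $y_j$ is matched with its own parameter $x_i=-y_j$}.
Since the $\CS_v$ have nonnegative coefficients, it is clear that the $y_j$
may be nonnegative. The negative values are the new feature, and by
(\ref{intro}) they record the barred entries of $w$.

To prove (\ref{intro}), we compare $\X_w$ with the product of a Lagrangian
Schubert variety and $k$ projective spaces. The comparison is algebraic. It
uses the nilCoxeter algebra formulas of \cite{FS, FK, Lam}, in the form
given in \cite{T}. It was known that $\CS_w$ splits positively into
$Q$-functions and polynomials in $Y$ \cite{BH, T}, and we show that
positivity survives the substitutions $y_j=-x_i$. The degrees of the two
varieties agree only up to a subexponential factor, but this loss
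disappears when the comparison is applied to a high power of $\CS_v$. The
passage from (\ref{intro}) to the boundary is the standard one of \cite{VK,
KOO}; see also \cite{BO}.

A second argument, based on the Hodge index theorem, shows that the
normalized intersection numbers of {\em any} sequence of irreducible
subvarieties of growing dimension accumulate on the same boundary. It also
shows that the normalized Schur numbers of nef vector bundles on varieties
of growing dimension accumulate on the Thoma simplex.

We work in type C until the last section. After the preliminaries in \S
\ref{prelims}, the positive expansion is established in \S \ref{split} and
formula (\ref{intro}) in \S \ref{degrees}. The boundary and the nonnegative
specializations are determined in \S \ref{boundary}, and general
subvarieties are studied in \S \ref{subvars}. The changes needed for the
orthogonal groups are given in \S \ref{ogps}.

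\section{Preliminaries}
\label{prelims}

\subsection{Schur $Q$-functions}

All rings have real coefficients. We write $[b]f$ for the coefficient of a
basis element $b$ in $f$, and set $n\fall{m}=n(n-1)\cdots(n-m+1)$. For
$X=(x_1,x_2,\ldots)$, define
\[
q(t)=\sum_{r\geq 0}q_r(X)t^r=\prod_i\frac{1+x_it}{1-x_it}.
\]
The ring $\Gamma$ generated by the $q_r$ is the polynomial ring in the odd
power sums. It has a basis of Schur $Q$-functions $Q_\mu$, indexed by
strict partitions. We use the following facts from \cite[III.8]{M}. Each
$Q_\mu$ has nonnegative coefficients, and $Q_\mu Q_\eta$ is a nonnegative
combination of the $Q_\nu$ with $\nu\supset\mu$. If $g^\mu$ is the number
of standard shifted tableaux of shape $\mu$, then
\begin{equation}
\label{hook}
[Q_\mu]\,q_1^{|\mu|}=2^{|\mu|-\ell(\mu)}g^\mu \qquad\text{and}\qquad
\frac{g^\mu}{|\mu|!}=\prod_i\frac{1}{\mu_i!}\,
\prod_{i<j}\frac{\mu_i-\mu_j}{\mu_i+\mu_j}.
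\end{equation}

Let $\eta$ be a strict partition of $m$. Ivanov \cite{I} proved that
$|\mu|\fall{m}g^{\mu/\eta}/g^\mu$ is the value at $X=\mu$ of an
inhomogeneous element of $\Gamma$ with top degree part
$2^{-\ell(\eta)}Q_\eta$. By the Pieri rule, this gives
\begin{equation}
\label{ivanov}
|\mu|\fall{m}\,\frac{[Q_\mu]\,Q_\eta q_1^{|\mu|-m}}{[Q_\mu]\,q_1^{|\mu|}}
=Q_\eta(\mu/2)+O\bigl((1+|\mu|)^{m-1}\bigr),
\end{equation}
where the left hand side is zero if $|\mu|<m$.

Given a summable sequence $x$ of nonnegative reals and $\gamma\geq 0$, the
{\em specialization $(x,\gamma)$} of $\Gamma$ is defined by
\begin{equation}
\label{spec}
q(t)\mapsto e^{\gamma t}\prod_i\frac{1+x_it}{1-x_it}.
\end{equation}
It is a limit of evaluations at finite lists of nonnegative numbers, so it
is nonnegative on every $Q_\mu$.

\subsection{Signed permutations}

Let $W_n$ be the group of signed permutations $w=(w_1,\ldots,w_n)$, and
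$W_\infty=\cup_nW_n$. The simple reflections are the sign change $s_0$ and
the transpositions $s_i=(i,i+1)$. The element $w$ has a {\em descent} at
$i\geq 0$ if $w_i>w_{i+1}$, where $w_0=0$. The {\em inversions} of $w$ are
the roots
\[
e_j-e_i \ \text{ with } i<j,\ w_i>w_j, \qquad\text{and}\qquad
e_i+e_j \ \text{ with } i\leq j,\ w_i+w_j<0.
\]
Their number is the length $\ell(w)$. A factorization $w=uv$ is {\em
reduced} if $\ell(w)=\ell(u)+\ell(v)$. This holds exactly when every
inversion of $v$ is an inversion of $w$. For a strict partition $\zeta$ of
length $r$, let $w_\zeta$ be the element whose entries are
$-\zeta_1,\ldots,-\zeta_r$, followed by the unused positive integers in
increasing order.

\subsection{Schubert polynomials}

The nilCoxeter algebra of $W_n$ has a basis $u_w$, $w\in W_n$, where
$u_vu_w=u_{vw}$ if the lengths add and $u_vu_w=0$ otherwise. Let $\langle
f,w\rangle$ be the coefficient of $u_w$ in $f$. Write $u_i=u_{s_i}$, with
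$u_i=0$ for $i\geq n$. For $i\geq 1$, set
\begin{gather*}
A_i(t)=(1+tu_{n-1})\cdots(1+tu_i), \qquad
B_i(t)=(1+tu_i)\cdots(1+tu_{n-1}),\\
C(t)=A_1(t)(1+2tu_0)B_1(t).
\end{gather*}
Thus $B_i(t)=A_i(-t)^{-1}$. The elements $A_i(s)$ and $A_i(t)$ commute, and
so do $C(s)$ and $C(t)$ \cite{FS, FK}. Let $C(X)=C(x_1)C(x_2)\cdots$. The
type C Stanley function $F_w(X)=\langle C(X),w\rangle$ is a nonnegative
integer combination of $Q$-functions, and $F_{w_\zeta}=Q_\zeta$ \cite{BH,
Lam}. The Schubert polynomials
\begin{equation}
\label{Cdef}
\CS_w(X\,;Y)=\langle C(X)A_1(y_1)A_2(y_2)\cdots,\,w\rangle
\end{equation}
do not depend on $n$, and form a basis of $\Gamma[Y]=\Gamma[y_1,y_2,\ldots]$;
see \cite{BH, FK} and \cite[\S 1.3]{T}. If $w$ has no descent after $k$,
then (\ref{Cdef}) shows that $\CS_w\in\Gamma[y_1,\ldots,y_k]$. An element
of $\Gamma[Y]$ is {\em Schubert positive} if it is a nonnegative
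combination of the $\CS_w$.

Let $E_1\subset\cdots\subset E_n\subset V$ be the tautological isotropic
flag on $\Sp_{2n}/B$. There is a ring homomorphism
$\Gamma[Y]\to\HH^*(\Sp_{2n}/B)$ which sends $\CS_w$ to $[\X^w]$ if $w\in
W_n$, and to zero otherwise. It sends the series
\[
\ti^{(a)}(t)=q(t)\prod_{j\leq a}(1+y_jt)
\]
to the Chern polynomial of $V/E_{n-a}$, for $a\leq n$. We refer to
\cite[\S 10]{IMN} and \cite[\S 4.2]{T} for these facts.

\subsection{The Chevalley graph}
\label{graph}

Fix a set $\fraka=\{a_1<\cdots<a_p\}$ of nonnegative integers, and let
$k=a_p$. Let $W^\fraka$ consist of the $w\in W_\infty$ with all descents in
$\fraka$; it has finitely many elements of each length. The $\CS_w$ for
$w\in W^\fraka$ span a ring $R^\fraka$ with nonnegative structure
constants. It is the stable cohomology ring of the varieties $\X$ of the
introduction, and contains the coefficients of $\ti^{(a)}(t)$ for
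$a\in\fraka$.

Choose positive integers $l_a$ for $a\in\fraka$. Since
$\CS_{s_a}=q_1+y_1+\cdots+y_a$, we have
\begin{equation}
\label{Ldef}
L:=\sum_{a\in\fraka}l_a\CS_{s_a}=l\,q_1+\sum_j\la_jy_j,
\end{equation}
where $l\geq\la_1\geq\cdots\geq\la_k>0$ and $\la_j=0$ for $j>k$.
Chevalley's formula \cite{C} states that $L\,\CS_v=\sum\kappa(\beta)
\CS_{vs_\beta}$, summed over the positive roots $\beta$ with
$\ell(vs_\beta)=\ell(v)+1$. Here, for $i<j$,
\begin{equation}
\label{kappa}
\kappa(e_j-e_i)=\la_i-\la_j,\qquad \kappa(e_i+e_j)=2l-\la_i-\la_j,\qquad
\kappa(2e_i)=l-\la_i.
\end{equation}
The {\em Chevalley graph} has vertex set $W^\fraka$ and these edge
multiplicities. The number of paths from $v$ to $w$ is
\[
d(v,w)=[\CS_w]\,\CS_vL^{\ell(w)-\ell(v)}=\deg(\X_w\cap\X^v).
\]
Put $d(w)=d(1,w)>0$, so that $L^N=\sum_{\ell(w)=N}d(w)\CS_w$.

The {\em Martin kernel} is $K(v,w)=d(v,w)/d(w)$. The {\em Martin boundary}
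is the set of pointwise limits of the functions $K(\,\cdot\,,w)$ along
sequences with $\ell(w)\to\infty$. A linear form $\psi:R^\fraka\to\R$ is
{\em harmonic} if $\psi(1)=1$, $\psi(\CS_v)\geq 0$ for all $v$, and
$\psi(Lf)=\psi(f)$ for all $f$. We identify $\psi$ with the function
$v\mapsto\psi(\CS_v)$. The extreme points of the convex set of harmonic
forms make up the {\em minimal boundary}.

\section{Splitting Schubert polynomials with signs}
\label{split}

\subsection{A positive expansion}

Call an element of the nilCoxeter algebra {\em positive} if its
coefficients are polynomials with nonnegative integer coefficients.
Products of positive elements are positive. For $i\geq 1$, define
\[
T_i(t_1,\ldots,t_r)=B_{i+r-1}(t_r)\cdots B_{i+1}(t_2)B_i(t_1).
\]

\begin{lemma}
\label{stair}
We have
\[
T_i(t_1,\ldots,t_r)A_i(z)=A_{i+r}(z)\,U_r\,T_{i+1}(t_1,\ldots,t_r),
\]
where $U_r=(1+(z+t_r)u_{i+r-1})\cdots(1+(z+t_1)u_i)$.
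\end{lemma}
\begin{proof}
As $B_m(t)=A_m(-t)^{-1}$ commutes with $A_m(z)$, we have
\[
B_m(t)A_m(z)=A_m(z)B_m(t)=A_{m+1}(z)(1+(z+t)u_m)B_{m+1}(t).
\]
Multiply the identity for $r-1$ on the left by $B_{i+r-1}(t_r)$, and apply
this relation with $m=i+r-1$. The factor $B_{i+r}(t_r)$ which appears
commutes with $U_{r-1}$, so the result follows by induction on $r$.
\end{proof}

Let $J\subset\{1,\ldots,k\}$. Set $\epsilon_j=-1$ for $j\in J$ and
$\epsilon_j=1$ otherwise, and define
\[
\Pi_J=\Bigl(\prod_{j\in J}C(z_j)\Bigr)
A_1(\epsilon_1z_1)\cdots A_k(\epsilon_kz_k).
\]
Let $\rho_J:\Gamma[y_1,\ldots,y_k]\to\Gamma[z_1,\ldots,z_k]$ be the ring
homomorphism which adjoins the variables $z_j$, $j\in J$, to $X$ and sends
each $y_j$ to $\epsilon_jz_j$. If $w$ has no descent after $k$, then
(\ref{Cdef}) gives
\begin{equation}
\label{rho}
\rho_J(\CS_w)=\sum_{uv=w}F_u(X)\,\langle\Pi_J,v\rangle,
\end{equation}
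where the sum is over reduced factorizations.

\begin{prop}
\label{pos}
The element $\Pi_J$ is positive. If $w$ has no descent after $k$, then
$\rho_J(\CS_w)$ is a nonnegative integer combination of the products
$Q_\mu(X)z^c$.
\end{prop}
\begin{proof}
In this proof $P$ denotes a positive element, which may change from one
occurrence to the next. We claim that
\[
C(t_r)\cdots C(t_1)=P\,T_1(t_1,\ldots,t_r).
\]
By induction, the left hand side is
$P\,T_1(t_2,\ldots,t_r)A_1(t_1)(1+2t_1u_0)B_1(t_1)$. Apply Lemma
\ref{stair}, and note that $u_0$ commutes with $T_2(t_2,\ldots,t_r)$. We
obtain $P\,T_2(t_2,\ldots,t_r)B_1(t_1)$, which proves the claim.

Let $\mathbf{z}_j$ be the list of the $z_i$ with $i\in J$ and $i\geq j$, in
increasing order of $i$. The claim gives $\prod_{j\in
J}C(z_j)=P\,T_1(\mathbf{z}_1)$. Moreover, for each $j$ we have
\[
T_j(\mathbf{z}_j)A_j(\epsilon_jz_j)=P\,T_{j+1}(\mathbf{z}_{j+1}).
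\]
For $j\notin J$ this is Lemma \ref{stair}. For $j\in J$ it holds with
$P=1$, since the last factor $B_j(z_j)$ of $T_j(\mathbf{z}_j)$ cancels
$A_j(-z_j)$. The list $\mathbf{z}_{k+1}$ is empty, so $\Pi_J$ is positive.
The second assertion follows from (\ref{rho}).
\end{proof}

\subsection{A distinguished term}

We next locate one term in the expansion (\ref{rho}), when $J$ is the set
of barred positions among the first $k$.

\begin{lemma}
\label{factor}
Suppose that $w$ has no descent after $k$, and let
$-\zeta_1,\ldots,-\zeta_r$ be its negative entries in positions after $k$.
Then $w=w_\zeta v$ is a reduced factorization, where
$0<v_{k+1}<v_{k+2}<\cdots$. For $j\leq k$, the entries $v_j$ and $w_j$ have
the same sign, and $0\leq|v_j|-|w_j|\leq r$.
\end{lemma}
\begin{proof}
Let $v=w_\zeta^{-1}w$. Then $v_{k+i}=i$ for $1\leq i\leq r$. In every other
position $j$, the entry $v_j$ has the sign of $w_j$, and
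$|v_j|=|w_j|+\#\{i\mid\zeta_i>|w_j|\}>r$. On these other positions, $v$ and
$w$ have the same inversions. Any further inversion of $v$ involves
positions $j\leq k$ and $k+i$ with $1\leq i\leq r$. It equals $e_{k+i}-e_j$
if $v_j>0$, and $e_j+e_{k+i}$ if $v_j<0$. Since $w_{k+i}<0$, in both cases
it is an inversion of $w$.
\end{proof}

\begin{lemma}
\label{code}
Suppose that $0<v_{k+1}<v_{k+2}<\cdots$, and let $J=\{j\mid v_j<0\}$. Then
$\langle\Pi_J,v\rangle$ contains a monomial $z^b$ with
$\bigl|b_j-|v_j|\bigr|\leq k$ for all $j\leq k$.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $\Pi'$ be the
positive element attached to $k-1$ and $J\smallsetminus\{k\}$.

If $v_k>0$, then $\Pi_J=\Pi'A_k(z_k)$. Let $c=\#\{i>k\mid v_i<v_k\}$, so
that $v_k-k\leq c<v_k$. Moving the entry $v_k$ by $c$ places to the right
gives an element $v'$ and a reduced factorization $v=v'(s_{k+c-1}\cdots
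s_k)$. The second factor has coefficient $z_k^c$ in $A_k(z_k)$, and the
inductive hypothesis applies to $v'$.

If $v_k<0$, then $\Pi_J=C(z_k)\Pi'A_k(-z_k)$. Now $v$ has no descent at any
position $i\geq k$. Hence only the constant term of $A_k(-z_k)$
contributes, and $\langle\Pi_J,v\rangle=\langle C(z_k)\Pi',v\rangle$. Lemma
\ref{factor}, with $k-1$ in place of $k$, gives a reduced factorization
$v=w_{(m)}v'$ with $m=|v_k|$, in which the first $k-1$ entries change by at
most one. The element $w_{(m)}=s_{m-1}\cdots s_1s_0$ has coefficient
$2z_k^m$ in $C(z_k)$, and the inductive hypothesis again applies to $v'$.

In both cases the two factors are positive, so the monomial obtained is not
cancelled.
\end{proof}

For the rest of this section and the next, $w$ is an element of $W^\fraka$
of length $N\geq 2$, the partition $\zeta$ and its length $r$ are as in
Lemma \ref{factor}, and $J=\{j\leq k\mid w_j<0\}$. Implied constants never
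depend on $w$. We have $|\zeta|\leq N$, and therefore $r\leq\sqrt{2N}$.
Equation (\ref{rho}), Proposition \ref{pos}, and the last two lemmas give
the following result.

\begin{prop}
\label{term}
There is a vector $b=(b_1,\ldots,b_k)$ of nonnegative integers such that
\[
[Q_\zeta z^b]\,\rho_J(\CS_w)\geq 1, \qquad |\zeta|+|b|=N,
\qquad b_j=|w_j|+O(\sqrt N).
\]
In particular, $\|w\|=|\zeta|+|w_1|+\cdots+|w_k|=N+O(\sqrt N)$.
\end{prop}

\section{Degrees of Richardson varieties}
\label{degrees}

\subsection{The parameter space}

For $j\leq k$ and $t\in\R$, let $\delta_j(t)=\la_j$ if $t\geq 0$, and
$\delta_j(t)=2l-\la_j$ if $t<0$. These are positive integers.

\begin{defn}
\label{Omega}
Let $\Omega$ be the set of pairs $\om=(\al,y)$, where
$\al=(\al_1\geq\al_2\geq\cdots\geq 0)$ and $y\in\R^k$, such that
\[
2l\sum_i\al_i+\sum_{j=1}^k\delta_j(y_j)\,|y_j|\leq 1
\]
and $y_j\leq y_{j+1}$ whenever $0\leq j<k$ and $j\notin\fraka$. Here
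$y_0=0$. The set $\Omega$ is compact in the topology of coordinatewise
convergence.
\end{defn}

Given $\om\in\Omega$, let $x$ consist of the $\al_i$ together with the
$|y_j|$ for which $y_j<0$. Let $\ph_\om:R^\fraka\to\R$ be the evaluation at
$y$ and at the specialization $(x,\gamma)$, where $\gamma\geq 0$ is
determined by
\[
\ph_\om(L)=l\gamma+2l\sum_i\al_i+\sum_j\delta_j(y_j)\,|y_j|=1.
\]

\begin{lemma}
\label{sep}
Each $\ph_\om$ is harmonic. For $f\in R^\fraka$, the function
$\om\mapsto\ph_\om(f)$ is continuous. The coefficients of the series
$\ti^{(a)}(t)$, $a\in\fraka$, separate the points of $\Omega$.
\end{lemma}
\begin{proof}
The map $\ph_\om$ is the composite of $\rho_{\{j\,\mid\,y_j<0\}}$ with the
evaluation at $(\al,\gamma)$ and $z_j=|y_j|$. Thus $\ph_\om(\CS_v)\geq 0$
by Proposition \ref{pos}, and $\ph_\om$ is harmonic.

The value of $q_1$ is $(1-\sum\la_jy_j)/l$. The values of the higher odd
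power sums are the series $\sum_ix_i^m$, which converge uniformly on
$\Omega$ because $\al_i\leq 1/i$. This proves continuity.

The product $\ti^{(a_1)}(t)\ti^{(a_1)}(-t)=\prod_{j\leq a_1}(1-y_j^2t^2)$
determines the increasing nonnegative sequence $y_1,\ldots,y_{a_1}$. The
quotient $\ti^{(a_{i+1})}(t)/\ti^{(a_i)}(t)$ determines the increasing
sequence of the $y_j$ with $a_i<j\leq a_{i+1}$. Finally,
$\ph_\om(\ti^{(k)}(t))$ is a meromorphic function whose poles, with
multiplicity, are the reciprocals of the nonzero $\al_i$.
\end{proof}

Write $\delta_j=\delta_j(w_j)$, and attach to $w$ the point
\[
\om(w)=\Bigl(\frac{\zeta}{2l\|w\|}\ ;\ \frac{w_1}{\delta_1\|w\|},\ldots,
\frac{w_k}{\delta_k\|w\|}\Bigr)\in\Omega.
\]
This point has $\gamma=0$, and $\ph_{\om(w)}$ is the evaluation in
(\ref{intro}). Set
\[
\Lambda=\rho_J(L)=l\,q_1+\delta_1z_1+\cdots+\delta_kz_k.
\]

\subsection{A lower bound for the degree}

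\begin{prop}
\label{lower}
For $b$ as in Proposition \ref{term}, we have
\[
[Q_\zeta z^b]\,\Lambda^N\leq d(w)\exp\bigl(O(\sqrt N\log N)\bigr).
\]
\end{prop}
\begin{proof}
By (\ref{hook}), the left hand side is at most
\begin{equation}
\label{target}
\Bigl(N!\,\frac{g^\zeta}{|\zeta|!}\prod_j\frac{1}{b_j!}\Bigr)
\Bigl((2l)^{|\zeta|}\prod_j\delta_j^{\,b_j}\Bigr).
\end{equation}
The suffixes of a reduced word for $w$ form a path in the Chevalley graph
which uses each inversion of $w$ exactly once. If $w$ has $\mathrm{Red}(w)$
reduced words, it follows that
\begin{equation}
\label{weak}
d(w)\geq\mathrm{Red}(w)\prod_\beta\kappa(\beta),
\end{equation}
where $\beta$ runs over the inversions of $w$. We compare the two factors
of (\ref{weak}) with those of (\ref{target}).

Since $w\in W^\fraka$, each $\kappa(\beta)$ in (\ref{weak}) is a positive
integer. For $j\leq k$, there are at least $|w_j|-k$ positions $m>k$ with
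$|w_m|<|w_j|$. By (\ref{kappa}), each gives an inversion with
$\kappa=\delta_j$. In the same way, the entry $-\zeta_i$ gives at least
$\zeta_i-k-1$ inversions with $\kappa=2l$. Therefore
\begin{equation}
\label{weights}
\prod_\beta\kappa(\beta)\geq
e^{-O(\sqrt N)}\,(2l)^{|\zeta|}\prod_j\delta_j^{\,b_j}.
\end{equation}

For $u\in W_\infty$, let $\nu(u)$ be the strict partition whose parts are
the $m\geq 1$ with $u^{-1}(k+m)\leq k$. Any removable box of $\nu(u)$ can
be removed by passing to a proper suffix of a reduced word for $u$, as
follows. If $m\geq 2$ is a part and $m-1$ is not, then
$u^{-1}(k+m-1)>u^{-1}(k+m)$, and we replace $u$ by $s_{k+m-1}u$. If $1$ is
a part, we replace $u$ by the shortest element $u'$ of the coset
$W_{k+1}u$, using a fixed reduced word for $u(u')^{-1}$. We then have
\begin{equation}
\label{exit}
0<(u')^{-1}(1)<\cdots<(u')^{-1}(k+1),
\end{equation}
so $(u')^{-1}(k+1)>k$. Thus the part $1$ disappears and the other parts are
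unchanged.

Let $\nu=\nu(w)$. Removing boxes in the reverse order of a standard shifted
tableau of shape $\nu$ produces an initial segment of a reduced word for
$w$. The first operation above uses the letter $k+m-1>k$, and the second
uses only letters at most $k$. Hence the segments of two different tableaux
disagree in some letter, and $\mathrm{Red}(w)\geq g^\nu$.

The partition $\nu$ is obtained from the strict partition $\nu^+$ with
parts $\zeta_1,\ldots,\zeta_r$, $|w_1|,\ldots,|w_k|$ by subtracting $k$
from each part and discarding the nonpositive parts. Thus $|\nu|=N+O(\sqrt
N)$. The product formula (\ref{hook}) gives
\[
\frac{g^\nu}{|\nu|!}\geq\frac{g^{\nu^+}}{|\nu^+|!}\geq
\|w\|^{-k(r+k)}\,\frac{g^\zeta}{|\zeta|!}\prod_{j\leq k}\frac{1}{|w_j|!}.
\]
Changing an integer of size $O(N)$ by $O(\sqrt N)$ changes the logarithm of
its factorial by $O(\sqrt N\log N)$. So the first factor of (\ref{target})
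is at most $\mathrm{Red}(w)\exp(O(\sqrt N\log N))$. Together with
(\ref{weak}) and (\ref{weights}), this proves the proposition.
\end{proof}

\subsection{The asymptotic formula}

\begin{thm}
\label{main}
Fix $v\in W^\fraka$. Uniformly for $w\in W^\fraka$ of length $N$, we have
\[
K(v,w)=\ph_{\om(w)}(\CS_v)+O(N^{-1/4}\log N).
\]
\end{thm}
\begin{proof}
We may assume that $M=\ell(v)$ is positive and that $N$ is large. Let
$f=d(v)\CS_v$, so that both $f$ and $L^M-f$ are Schubert positive. Write
$\ph=\ph_{\om(w)}$, and note that $0\leq\ph(f)\leq 1$. Put $m=\lceil
N^{3/4}\rceil$ and
\[
I_i=\frac{1}{d(w)}\,[\CS_w]\,f^iL^{N-Mi}.
\]
Then $I_1=d(v)K(v,w)$. We estimate $I_m$ from both sides.

For the lower bound, let $N_1=\lfloor N/M\rfloor$. The numbers
\[
\pi_s=\frac{1}{d(w)}\binom{N_1}{s}\,
[\CS_w]\,f^s(L^M-f)^{N_1-s}L^{N-MN_1},\qquad 0\leq s\leq N_1,
\]
are nonnegative and sum to one. The binomial theorem gives
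$I_i=\sum_s\pi_s\,s\fall{i}/N_1\fall{i}$. In particular, the mean of
$s/N_1$ is $I_1$. Write $t_+=\max(t,0)$. We have
$s\fall{m}/N_1\fall{m}\geq((s-m)_+/N_1)^m$, and the right hand side is a
convex function of $s$. By Jensen's inequality,
\begin{equation}
\label{below}
I_m\geq(I_1-m/N_1)_+^{\,m}.
\end{equation}

For the upper bound, let $b$ be as in Proposition \ref{term}, and set
\[
S_i=[Q_\zeta z^b]\,\rho_J(f)^i\Lambda^{N-Mi}.
\]
Since $f^mL^{N-Mm}$ is Schubert positive, Propositions \ref{pos} and
\ref{term} imply that
\begin{equation}
\label{compare}
d(w)I_m\leq S_m.
\end{equation}

Let $G\in\Gamma[z_1,\ldots,z_k]$ be a fixed homogeneous element of degree
$M$, and let $N'=|\mu|+|c|\geq M$. We claim that
\begin{equation}
\label{product}
\frac{[Q_\mu z^c]\,G\Lambda^{N'-M}}{[Q_\mu z^c]\,\Lambda^{N'}}=
G\Bigl(\frac{\mu}{2lN'}\,;\frac{c_1}{\delta_1N'},\ldots,
\frac{c_k}{\delta_kN'}\Bigr)+O(1/N').
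\end{equation}
It suffices to take $G=Q_\eta z^e$. By the multinomial theorem, the left
hand side is then
\[
\frac{1}{(N')\fall{M}}\cdot
\frac{|\mu|\fall{|\eta|}\,[Q_\mu]\,Q_\eta q_1^{|\mu|-|\eta|}}
{l^{|\eta|}\,[Q_\mu]\,q_1^{|\mu|}}\cdot
\prod_j\frac{c_j\fall{e_j}}{\delta_j^{\,e_j}},
\]
and the claim follows from (\ref{ivanov}).

Let $0\leq i<m$ and $N'=N-Mi$. On elements $H$ of degree $N'$, the linear
form $H\mapsto[Q_\zeta z^b]\,\rho_J(f)^iH$ is a nonnegative combination of
the forms $[Q_\mu z^c]$ with $\mu\subset\zeta$, $c\leq b$, and
$|\mu|+|c|=N'$. For any such pair, the vectors $(\mu,c)/N'$ and
$(\zeta,|w_1|,\ldots,|w_k|)/\|w\|$ are at $\ell^1$-distance $O(m/N)$. The
function $\rho_J(f)$ is a polynomial in the $z_j$ and finitely many power
sums, so it is Lipschitz on bounded subsets of $\ell^1$. Therefore the
ratio (\ref{product}) for $G=\rho_J(f)$ is at most $\ph(f)+C_0m/N$. The
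constant $C_0$ may be chosen independently of $w$, because there are only
finitely many sets $J$. Applying our linear form to
$H=\rho_J(f)\Lambda^{N'-M}$ and to $H=\Lambda^{N'}$, we obtain
\[
S_{i+1}\leq(\ph(f)+C_0m/N)\,S_i.
\]
With (\ref{compare}) and Proposition \ref{lower}, this gives
\begin{equation}
\label{above}
I_m\leq(\ph(f)+C_0m/N)^m\exp\bigl(O(\sqrt N\log N)\bigr).
\end{equation}

Taking $m$-th roots in (\ref{below}) and (\ref{above}), we conclude that
\[
d(v)K(v,w)\leq d(v)\ph(\CS_v)+O(N^{-1/4}\log N).
\]
This holds for each of the finitely many $v\in W^\fraka$ of length $M$. The
sums of $d(v)K(v,w)$ and of $d(v)\ph(\CS_v)$ over these $v$ both equal one.
The reverse inequalities follow.
\end{proof}

\begin{example}
Let $\fraka=\{0,1\}$ and $l_0=l_1=1$, so that $l=2$ and $\la_1=1$. Take
$w=w_{(N)}=(-N,1,2,\ldots)$. For $N\geq 2$, the edges into $w$ come from
$w_{(N-1)}$, with multiplicity $3$, and from $(N,1,2,\ldots)$, with
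multiplicity $1$. Hence $d(w)=(3^N-1)/2$ and $d(s_0,w)=3^{N-1}$, so that
$K(s_0,w)\to 2/3$ and $K(s_1,w)\to 1/3$. These limits are the values of
$\CS_{s_0}=2x_1$ and $\CS_{s_1}=2x_1+y_1$ at $x_1=1/3$ and $y_1=-1/3$, in
agreement with Theorem \ref{main}.
\end{example}

When $k=0$, equation (\ref{ivanov}) gives the better error term $O(1/N)$.
We do not know the optimal error term in general.

\section{The boundary and nonnegative specializations}
\label{boundary}

If $\psi$ is harmonic, the numbers $d(w)\psi(\CS_w)$ for $\ell(w)=N$ form a
probability distribution. Let $\mathbb{P}^\psi_N$ be its image under the
map $w\mapsto\om(w)$.

\begin{thm}
\label{bdry}
{\em (a)} For every harmonic form $\psi$ on $R^\fraka$, there is a unique
Borel probability measure $\mathbb{P}$ on $\Omega$ such that
$\psi=\int_\Omega\ph_\om\,d\mathbb{P}(\om)$. The measures
$\mathbb{P}_N^\psi$ converge weakly to $\mathbb{P}$.

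\smallskip
\noindent
{\em (b)} Along a sequence with $\ell(w)\to\infty$, the functions
$K(\,\cdot\,,w)$ converge if and only if $\om(w)$ converges to a point
$\om\in\Omega$. The limit is then $\ph_\om$.

\smallskip
\noindent
{\em (c)} The Martin boundary and the minimal boundary of the Chevalley
graph both equal $\{\ph_\om\mid\om\in\Omega\}$, and are homeomorphic to
$\Omega$.
\end{thm}
\begin{proof}
By Lemma \ref{sep} and the Stone--Weierstrass theorem, the functions
$\om\mapsto\ph_\om(f)$ for $f\in R^\fraka$ are dense among the continuous
functions on $\Omega$. This gives uniqueness in (a). For $N\geq\ell(v)$,
Theorem \ref{main} yields
\[
\psi(\CS_v)=\sum_{\ell(w)=N}d(w)\psi(\CS_w)K(v,w)=
\int_\Omega\ph_\om(\CS_v)\,d\mathbb{P}_N^\psi(\om)+o(1).
\]
Thus every weak limit point of the $\mathbb{P}^\psi_N$ represents $\psi$,
and (a) follows by compactness.

The map $\om\mapsto\ph_\om$ is continuous and injective on a compact space,
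so it is a homeomorphism onto its image. Part (b) now follows from Theorem
\ref{main}. By (a), the extreme harmonic forms correspond to the point
masses. For $\psi=\ph_\om$, the measures $\mathbb{P}_N^\psi$ converge to
the point mass at $\om$. Hence every $\om$ is a limit of points $\om(w)$
with $\ell(w)\to\infty$, which proves (c).
\end{proof}

For $\psi=\ph_\om$, part (a) is a law of large numbers. If $w$ is a random
element of length $N$ with distribution $d(w)\ph_\om(\CS_w)$, then
$w_j/N\to\delta_j(y_j)y_j$ for $j\leq k$ and $\zeta_i/N\to 2l\al_i$, in
probability.

\begin{cor}
\label{ET}
{\em (a)} The algebra homomorphisms $\ph:R^\fraka\to\R$ with $\ph(L)=1$
which are nonnegative on all Schubert classes are exactly the $\ph_\om$,
$\om\in\Omega$.

\smallskip
\noindent
{\em (b)} An algebra homomorphism $\ph:\Gamma[Y]\to\R$ is nonnegative on
all the $\CS_w$ if and only if its restriction to $\Gamma$ is a
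specialization $(x,\gamma)$ as in {\em (\ref{spec})}, and for every $c>0$
we have
\[
\#\{j\mid\ph(y_j)=-c\}\leq\#\{i\mid x_i=c\}.
\]
\end{cor}
\begin{proof}
A homomorphism as in (a) is harmonic. Since $\ph(f^2)=\ph(f)^2$, each
function $\om\mapsto\ph_\om(f)$ has variance zero for the measure
$\mathbb{P}$ of Theorem \ref{bdry}. So $\mathbb{P}$ is a point mass.

The condition in (b) is sufficient by Proposition \ref{pos}. For necessity,
restrict $\ph$ to $R^\fraka=\Gamma[y_1,\ldots,y_k]$, where
$\fraka=\{0,\ldots,k\}$. If $\ph(L)=0$, the restriction vanishes in
positive degrees, because $L^{\ell(v)}-d(v)\CS_v$ is Schubert positive.
Otherwise we rescale by the grading and apply (a). In both cases the
condition holds for $y_1,\ldots,y_k$. The positive entries of $x$ are
determined by $\ph(q(t))$, and $k$ is arbitrary, so the result follows.
\end{proof}

\begin{example}
Let $\fraka=\{k\}$ and $l_k=1$. The Schubert classes are then the theta
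polynomials $\Theta_\nu(X\,;Y)$ of \cite{BKT1}, indexed by $k$-strict
partitions. The boundary of this graph of partitions is
\[
\Omega=\Bigl\{\al_1\geq\al_2\geq\cdots\geq 0,\ \ 0\leq y_1\leq\cdots\leq
y_k\ \Bigm|\ 2\sum\al_i+\sum y_j\leq 1\Bigr\}.
\]
The case $k=0$ is the theorem of Nazarov and Ivanov \cite{N, I}.
\end{example}

\section{Subvarieties of large dimension}
\label{subvars}

Let $Z$ be an irreducible complex projective variety of dimension $N$, and
$L$ a nef class with $\int_ZL^N>0$. For a homogeneous class $f$ of degree
at most $N$, define
\[
K_Z(f)=\int_Zf\,L^{N-\deg f}\Bigm/\int_ZL^N.
\]
For a vector bundle $E$ with Chern polynomial $c(E;t)$, define the Segre
classes $h_j$ by $\sum_jh_jt^j=c(E;-t)^{-1}$. The next lemma applies the
Hodge index theorem to several hyperplane classes at once. The same
principle underlies the log-concavity results for Schur polynomials in
\cite{HMMS}.

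\begin{lemma}
\label{hodge}
If $E$ is nef, $j\geq 0$, $m\geq 2$, and $N\geq mj+2$, then
\[
(m-1)\,K_Z(h_{j+1}^2h_j^{m-2})\,K_Z(h_j^m)\leq m\,K_Z(h_{j+1}h_j^{m-1})^2.
\]
\end{lemma}
\begin{proof}
Let $e$ be the rank of $E$. Consider the $m$-fold fiber product over $Z$ of
the bundle of rank one quotients of $E$. Its hyperplane classes
$\xi_1,\ldots,\xi_m$ are nef, and $\prod_i\xi_i^{e-1+j_i}$ pushes forward
to $\prod_ih_{j_i}$. Set $\xi=\sum\xi_i$ and
$\Xi=L^{N-mj-2}\prod_i\xi_i^{e-1+j}$. The Hodge index inequality for nef
classes \cite[\S 1.6]{Laz} states that
$(\xi^2\cdot\Xi)(L^2\cdot\Xi)\leq(\xi\cdot L\cdot\Xi)^2$. After division by
$\int_ZL^N$, these three intersection numbers are
\[
m(m-1)K_Z(h_{j+1}^2h_j^{m-2})+mK_Z(h_{j+2}h_j^{m-1}),\quad K_Z(h_j^m),\quad
mK_Z(h_{j+1}h_j^{m-1}).
\]
All terms are nonnegative, and we drop the one involving $h_{j+2}$.
\end{proof}

\begin{thm}
\label{sub}
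Fix $\fraka$ and $L$. Let $Z_i$ be irreducible subvarieties of the
corresponding flag varieties $\Sp_{2n_i}/P$, with $\dim Z_i\to\infty$. Then
$K_{Z_i}$ has a pointwise convergent subsequence on $R^\fraka$, and every
such limit equals $\ph_\om$ for some $\om\in\Omega$. In particular,
\[
K_{Z_i}(fg)-K_{Z_i}(f)K_{Z_i}(g)\to 0 \qquad\text{for all } f,g\in R^\fraka.
\]
\end{thm}
\begin{proof}
By Kleiman's transversality theorem \cite{Kl}, Schubert classes have
nonnegative intersection numbers with $Z_i$. Hence $0\leq
K_{Z_i}(\CS_v)\leq 1/d(v)$. Convergent subsequences therefore exist, and
their limits are harmonic. Let $\mathbb{P}$ be the measure on $\Omega$
which represents such a limit.

Fix $a\in\fraka$. Let $h_j\in R^\fraka$ be the coefficients of
$\ti^{(a)}(-t)^{-1}$, viewed as functions on $\Omega$. They represent the
Segre classes of the globally generated bundles $V/E_{n-a}$. We show by
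induction that each $h_j$ is constant almost everywhere, starting from
$h_0=1$. Suppose that $h_j=c$ almost everywhere. If $c>0$, passing to the
limit in Lemma \ref{hodge} and cancelling $c^{2m-2}$ gives
\[
(m-1)\int h_{j+1}^2\,d\mathbb{P}\leq
m\Bigl(\int h_{j+1}\,d\mathbb{P}\Bigr)^2
\]
for all $m\geq 2$. Thus $h_{j+1}$ has variance zero. If $c=0$, then $j\geq
1$. The classes $h_{j+1}$ and $h_1h_j-h_{j+1}$ are pullbacks of Schubert
classes from a Grassmannian, so they are Schubert positive. Hence $0\leq
h_{j+1}\leq h_1h_j=0$ almost everywhere. This completes the induction.

By Lemma \ref{sep}, the functions $h_j$ for the various $a\in\fraka$
separate points. It follows that $\mathbb{P}$ is a point mass.
\end{proof}

Recall that the {\em Thoma simplex} is the set of real specializations of
the ring of symmetric functions which send the Schur function $s_{(1)}$ to
$1$ and are nonnegative on all Schur functions $s_\nu$.

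\begin{cor}
Let $E_i$ be nef vector bundles on irreducible projective varieties $Z_i$
of dimensions $N_i\to\infty$, with $\int_{Z_i}c_1(E_i)^{N_i}>0$. Take
$L=c_1(E_i)$. Then every pointwise limit of the functions $\nu\mapsto
K_{Z_i}(s_\nu(E_i))$ is a point of the Thoma simplex.
\end{cor}
\begin{proof}
The Schur numbers of a nef bundle are nonnegative; see \cite{FL} and
\cite[\S 8.3]{Laz}. The limit is therefore a harmonic function on Young's
lattice. By \cite{Th, VK}, it is represented by a probability measure on
the Thoma simplex. The induction in the proof of Theorem \ref{sub} shows
that this measure is a point mass.
\end{proof}

\section{The orthogonal groups}
\label{ogps}

The Schubert polynomials of type B are $\BS_w=2^{-s(w)}\CS_w$, where $s(w)$
is the number of negative entries of $w$ \cite{BH}. They span the same
rings and cones as the $\CS_w$, and the Chern polynomials of the bundles
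$V/E_{n-a}$ are again the $\ti^{(a)}(t)$. After doubling $L$ if necessary,
it has the form (\ref{Ldef}). The Martin kernel of type B is then
$2^{-s(v)}K(v,w)$. All our results therefore hold in type B, with $\BS_v$
in place of $\CS_v$.

For type D, we rename the sign change $\tau$ and set $s_0=\tau s_1\tau$.
The $s_i$ generate the group $\wt W_\infty$ of signed permutations with an
even number of negative entries. The inversions are those of \S
\ref{prelims} with $i<j$, and $w$ has a descent at $0$ if $w_1+w_2<0$. We
define the length on all of $W_\infty$ by counting these inversions, so
that $\ell(\tau)=0$. The resulting nilCoxeter algebra is that of type D,
extended by an element $\tau$ with $\tau^2=1$, $\tau u_1\tau=u_0$, and
$\tau u_i=u_i\tau$ for $i\geq 2$. The elements
\[
D(t)=A_2(t)(1+tu_1)(1+tu_0)B_2(t)
\]
commute with $\tau$ and with each other. The type D Schubert polynomials
$\DS_w$ are given by (\ref{Cdef}), with $D(X)$ in place of $C(X)$. The
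coefficients of $D(X)$ are nonnegative integer combinations of the
functions $P_\mu=2^{-\ell(\mu)}Q_\mu$. For $\zeta$ of length $r$, we have
\begin{equation}
\label{Pfun}
\langle D(X),\tau^rw_\zeta\rangle=P_{\zeta^-},\qquad
\zeta^-=(\zeta_1-1,\ldots,\zeta_r-1).
\end{equation}
For these facts, see \cite{BH, Lam} and \cite[\S 6]{T}. As before,
$\ti^{(a)}(t)$ represents the Chern polynomial of $V/E_{n-a}$ \cite{IMN}.

The diagram automorphism exchanges the nodes $0$ and $1$, so we may assume
that $0\in\fraka$ whenever $1\in\fraka$. Define $l$ and the $\la_j$ by
\[
L=\sum_{a\in\fraka}l_a\DS_{s_a}=l\,q_1+\sum_j\la_jy_j,
\]
where $\DS_{s_0}=q_1/2$, $\DS_{s_1}=q_1/2+y_1$, and
$\DS_{s_a}=q_1+y_1+\cdots+y_a$ for $a\geq 2$. The first two formulas in
(\ref{kappa}) remain valid. The numbers $2l$ and $\delta_j(t)$, $j\leq k$,
are still positive integers. Define $\Omega$ as in Definition \ref{Omega},
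but with the inequality $y_0\leq y_1$ replaced by $y_1+y_2\geq 0$. The
definitions of $\ph_\om$ and $\om(w)$ are unchanged.

\begin{thm}
With these conventions, Theorems \ref{main}, \ref{bdry}, \ref{sub} and
Corollary \ref{ET} hold in type D, with $\DS_w$ in place of $\CS_w$. In
particular, the Schubert polynomials of types B, C, and D have the same
nonnegative specializations.
\end{thm}
\begin{proof}
Replace $C(t)$ in the definition of $\Pi_J$ by
$D(t)\tau=A_1(t)\,\tau B_1(t)$. Then
\[
\rho_J(\DS_w)=\langle D(X)\,\tau^{|J|}\,\Pi_J,w\rangle.
\]
The proof of Proposition \ref{pos} used only that the middle factor of
$C(t)$ is positive and commutes with $u_i$ for $i\geq 2$. This is also true
of $\tau$. Lemmas \ref{factor} and \ref{code} hold in $W_\infty$ for the
new length, with the same proofs; the coefficient $2z_k^m$ becomes
$z_k^{m-1}$. Since $r+|J|$ is even, (\ref{Pfun}) shows that Proposition
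\ref{term} holds with $P_{\zeta^-}$ in place of $Q_\zeta$ and
$|\zeta^-|+|b|=N$.

If $k=0$, Theorem \ref{main} follows directly from (\ref{ivanov}). Assume
that $k\geq 1$. In the proof of Proposition \ref{lower}, use the coset of
the subgroup generated by $s_0,\ldots,s_k$. Then (\ref{exit}) becomes
$|(u')^{-1}(1)|<(u')^{-1}(2)<\cdots<(u')^{-1}(k+1)$, which still gives
$(u')^{-1}(k+1)>k$. When estimating $g^\nu$, compare $\nu$ with the
partition obtained by subtracting one from each part of $\nu^+$. This
yields Proposition \ref{lower} for $Q_{\zeta^-}$. The passage between
$Q_{\zeta^-}$ and $P_{\zeta^-}$ costs a factor of at most $2^r=e^{O(\sqrt
N)}$, and $\zeta^-$ is at $\ell^1$-distance $r$ from $\zeta$. The proof of
Theorem \ref{main} therefore goes through.

The remaining arguments need a change only when $0\notin\fraka$. In this
case $a=a_1\geq 2$, and $|y_1|\leq y_2\leq\cdots\leq y_a$ on $\Omega$. The
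series in Lemma \ref{sep} determine $\om$ only up to the sign of $y_1$, and
this sign is determined by $y_1\cdots y_a$. Consider the two half-spin
bundles on the Grassmannian of isotropic $(n-a)$-planes whose spaces of
sections are the half-spin representations. They are globally generated.
Their Chern roots are the $q_1/2+\sum_{j\in S}y_j$, where $S$ runs over the
even, respectively odd, subsets of $\{1,\ldots,a\}$. Thus their Chern
classes are elements of $R^\fraka$, independent of $n$. The difference of
their Chern characters is
\[
e^{q_1/2}\prod_{j\leq a}(1-e^{y_j})=(-1)^ay_1\cdots y_a+
\text{terms of higher degree}.
\]
Hence $y_1\cdots y_a\in R^\fraka$, and $R^\fraka$ separates the points of
$\Omega$, as required in \S \ref{boundary}. In the proof of Theorem
\ref{sub}, we apply the induction to these two bundles as well. It shows
that $y_1\cdots y_a$ is constant almost everywhere, so $\mathbb{P}$ is
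again a point mass.
\end{proof}

For $\fraka=\{k\}$ with $k\geq 2$ and $l_k=1$, the Schubert classes are the
eta polynomials of \cite{BKT2}. The boundary is then given by
$\al_1\geq\al_2\geq\cdots\geq 0$ and $|y_1|\leq y_2\leq\cdots\leq y_k$,
with $2\sum\al_i+\sum|y_j|\leq 1$. It consists of two copies of the
boundary for the theta polynomials, glued along the face $y_1=0$.

\end{document}
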